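\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Op}{Op}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Id}{\mathrm{Id}}
\renewcommand{\d}{\mathrm{d}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\bo}{\partial\Omega}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}

\title[Exact spaces for the Neumann problem]{The exact spaces for multiwave tomography in a cavity and for Neumann boundary control}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider waves with Neumann boundary conditions in a strictly convex domain with a variable speed, observed on a part of the boundary. Under the geometric control condition, we prove that the $L^2$ norm of the observation is equivalent to an explicit degenerate Sobolev norm of the Cauchy data. This identifies Lions' space $F$ for the Neumann problem. Equivalently, it describes all states that can be reached with $L^2$ Neumann controls. These states form a space that depends neither on the time nor on the control region, and the description holds only if the boundary is strictly convex. As an application, we solve the partial data problem of multiwave tomography by a Neumann series converging in the exact norm, with no restriction on the support of the source.
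\end{abstract}

\maketitle

\section{Introduction}

We determine the natural function spaces for multiwave (thermo- and photoacoustic) tomography in a domain with a sound hard wall, and for the dual problem of boundary control. In this model, a wave $u$ satisfies the Neumann condition on $\bo$, and one measures $u$ on $\Gamma_T=(0,T)\times\Gamma$, where $\Gamma\subset\bo$. Reconstruction methods have been developed in \cite{HK,SY,AM,NK,CO,SY2}. Stability follows from the theorem of Bardos, Lebeau and Rauch \cite{BLR}: if every ray reaches $\Gamma$ before time $T$, then $\|u\|_{L^2(\Gamma_T)}$ controls the Cauchy data in $L^2\times H^{-1}$.

The reverse inequality is false. A whispering gallery wave of frequency $\lambda$ can have a trace $\lambda^{1/3}$ times larger than its norm in $\Omega$. Thus the measurement operator is unbounded in the spaces in which it is stably invertible. Stefanov and Yang \cite{SY} work in a strictly convex domain and keep the source in a fixed $\Omega_0\Subset\Omega$, which excludes such waves. Without that restriction, one has to ask which norm of the source the data actually measure.

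In control theory, this question goes back to the Hilbert Uniqueness Method of Lions \cite{Li}. One defines a space $F$ by completing the smooth Cauchy data in the norm of the observation, and the controllable states form its dual. For Dirichlet controls, $F$ is the energy space. For Neumann controls in dimension $n\ge2$, two inclusions are known. Controls in $L^2$ reach every state of finite energy \cite{Li,LT89,BLR}. On the other hand, the solutions they produce lie in $H^{2/3}(\Omega)$. The latter is a theorem of Tataru \cite{Ta}, which followed work of Lasiecka and Triggiani \cite{LT90}; see \cite{PSV} for a recent account. To our knowledge, the reachable space between these two has not been identified in any domain where the variables do not separate. For the ball, see \cite{GR}.

The closest results change the norm on the boundary. Tataru \cite{Ta} estimates the trace by the energy in a norm that degenerates at the glancing set. Barnett, Hassell and Tacy \cite{BHT} prove upper and lower bounds of that kind for Neumann eigenfunctions and spectral clusters on the whole boundary. In strictly convex domains, a parametrix near the gliding rays and dispersive estimates were recently obtained in \cite{IS}. We keep the $L^2$ norm on the boundary, which is the norm of the controls and of the least squares method, and we find the norm in $\Omega$ that matches it.

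The main idea can be seen on rays. A ray meeting a strictly convex wall at a small angle $\theta$ reflects about $1/\theta$ times per unit time, and each reflection contributes about $1/\theta$ to $\int|u|^2$ over the boundary. This suggests the weight $\theta^{-2}$. Let $r$ be the distance to $\bo$, and let $\xi_r$ be the normal component of the unit covector. Then $\theta^2$ is comparable to $\xi_r^2+r$, and we are led to the norm
\[
\|f\|_X^2=\int_\Omega\left(|\partial_rf|^2+r|\nabla f|^2+|f|^2\right),
\]
with the first term taken near $\bo$. To turn this into a proof, we apply to the wave the inverse of an operator valued Airy operator, which nearly commutes with the wave equation. Its symbol is the familiar approximate invariant of whispering gallery rays. We then use a Rellich identity that pairs the wave with this transform. The resulting boundary term is $|u|^2$, in place of the indefinite expression $|u_t|^2-|\nabla_{\bo}u|^2$ of the usual multiplier method. No parametrix is needed.

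We obtain the following results. For a strictly convex boundary, Theorem~\ref{thm_st} identifies $F$ under the geometric control condition. Theorem~\ref{thm_c} states that the reachable space is exactly $X\times Y$, where $Y$ is spanned by $L^2$ and by the tangential derivatives of the functions in $X$. In particular, the Neumann control problem is well posed and exactly controllable in one and the same space. Theorem~\ref{thm_rec} gives an explicit reconstruction from partial data, by time reversal followed by a differential filter. Strict convexity cannot be removed. By Theorem~\ref{thm_nec}, it is necessary for the reachable space to be $X\times Y$. By Proposition~\ref{pr_T}, in a non-convex domain the reachable space can grow strictly with $T$ for all $T$. We do not describe it in such domains.

\section{Preliminaries}

\subsection{The model}
Let $\Omega\subset\R^n$, $n\ge2$, be a bounded connected domain with a smooth boundary. As in \cite{SY}, we take $P=-c^2\Delta_g$, with a smooth metric $g$ and a smooth speed $c>0$ on $\bar\Omega$. From now on, gradients, lengths, normals and geodesics refer to the metric $c^{-2}g$. The space $L^2=L^2(\Omega)$ is taken with the measure $\d\mu=c^{-2}\d\Vol_g$.

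Let $r\in C^\infty(\bar\Omega)$ be positive in $\Omega$ and equal to the distance to $\bo$ near $\bo$. We use boundary normal coordinates $(r,y)\in[0,r_0)\times\bo$. In these coordinates,
\[
|\xi|^2=\xi_r^2+|\eta|_r^2,\qquad \d\mu=e^{2m(r,y)}\d r\,\d S(y),\qquad m(0,y)=0,
\]
which defines the measure $\d S$. We write $|\eta|=|\eta|_0$ and $H=L^2(\bo,\d S)$. With $\partial_\nu=-\partial_r$, Green's formula reads
\[
(Pu,v)=\int_\Omega\langle\nabla u,\nabla\bar v\rangle\,\d\mu-\int_{\bo}(\partial_\nu u)\bar v\,\d S.
\]
The boundary is \emph{strictly convex} if
\[
k_0(y,\eta):=\partial_r|\eta|_r^2\big|_{r=0}>0\quad\text{for }\eta\ne0.
\]

By a \emph{Neumann wave} we mean a solution of
\begin{equation}\label{wave}
\left\{
\begin{array}{rcll}
(\partial_t^2+P)u&=&0&\text{in }\R\times\Omega,\\
\partial_\nu u|_{\R\times\bo}&=&0,\\
(u,\partial_tu)|_{t=0}&=&\mathbf f=(f_1,f_2).
\end{array}
\right.
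\end{equation}
We write $\mathbf u(t)=(u(t),u_t(t))=\mathbf U(t)\mathbf f$. Let $H^{-1}$ be the dual of $H^1(\Omega)$, and let $P_N:H^1(\Omega)\to H^{-1}$ be the Neumann realization of $P$. Then $\mathbf U(t)$ is a strongly continuous group on
\[
\cH=L^2\times H^{-1},
\]
with norm $O(1+|t|)$. We call $u$ \emph{elementary} if $f_1$ and $f_2$ are finite sums of Neumann eigenfunctions. Such a wave is smooth, and all its derivatives grow at most linearly in $t$. For a relatively open $\Gamma\subset\bo$, we set
\[
\Gamma_T=(0,T)\times\Gamma,\qquad \Lambda\mathbf f=u|_{\Gamma_T}.
\]
In tomography $\mathbf f=(f,0)$, and then we write $\Lambda f$.

\subsection{Function spaces}
Fix $r_1<r_0/2$ and a real $\chi\in C_0^\infty([0,r_1))$ equal to $1$ near $r=0$. Let $W_j$ be finitely many vector fields on $\bo$ that span each tangent space, and put $V_j=\chi(r)W_j$. Since $V_j$ is tangent to $\bo$, integration by parts defines $V_j:L^2\to H^{-1}$.

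Let $X$ and $Z$ be the subspaces of $L^2$ on which the following norms are finite:
\begin{align}
\|f\|_X^2&=\int_\Omega\left(|\chi\partial_rf|^2+r|\nabla f|^2+|f|^2\right)\d\mu,\label{X}\\
\|f\|_Z^2&=\|f\|_{L^2}^2+\sum_j\|V_jf\|_{X'}^2.\label{Z}
\end{align}
Duals are taken with respect to the $L^2$ pairing. By Lemma~\ref{lem_sp} below, $H^1(\Omega)$ is dense in $X$ and in $Z$, so both duals are subspaces of $H^{-1}$. The Hahn--Banach theorem gives
\[
Y:=Z'=L^2+\sum_jV_jX.
\]
The space of the Cauchy data will be
\[
\cF=Z\times X'.
\]
These spaces do not depend on $r_1$, $\chi$ or $W_j$. Indeed, multiplication by a smooth function preserves $X$, and a vector field vanishing on $\bo$ maps $X$ to $L^2$ and $L^2$ to $X'$.

We need a dyadic description of the norms. For $h>0$, let $N$ be the space of all $v\in L^2(\R_+;H)$ for which
\[
\|v\|_+^2=\|hv'\|^2+\|r^{1/2}v\|^2
\]
is finite. Here $v'=\partial_rv$, and a norm without a subscript is an $L^2$ norm. Let $\|\cdot\|_-$ be the norm of the dual space $N'$. We have
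\begin{equation}\label{airy}
h^{1/3}\|v\|+h^{2/3}\|v(0)\|_H\le C\|v\|_+ .
\end{equation}
This is elementary for $h=1$, and the substitution $r=h^{2/3}\tilde r$ gives the general case. By duality,
\begin{equation}\label{airy'}
\|w\|_-\le Ch^{-1/3}\|w\|,\qquad \|r^{1/2}w\|_-\le\|w\|,\qquad \|\delta(r)b\|_-\le Ch^{-2/3}\|b\|_H.
\end{equation}
Also, $\|hw'\|_-\le\|w\|$ if $w$ vanishes near $r=0$. A bounded operator on $H$ that is independent of $r$ acts on $N$ and on $N'$ with the same bound.

Let $R_0\ge1$ be the operator on $H$ with the quadratic form $\int_{\bo}(|\nabla_yb|^2+|b|^2)\,\d S$. Choose a real $\varphi\in C_0^\infty((1/4,4))$ with $\sum_{j\in\mathbf Z}\varphi(4^{-j}\lambda)^2=1$ for $\lambda>0$. From now on, $h$ runs over $1,1/2,1/4,\dots$, and
\[
\Pi_h=\varphi(h^2R_0),\qquad\text{so that}\quad\sum_h\Pi_h^2=\Id.
\]
We also set $\tilde\Pi_h=\tilde\varphi(h^2R_0)$, where $\tilde\varphi\in C_0^\infty((1/8,8))$ equals $1$ near $\supp\varphi$. For a function $f$ on $\Omega$, we regard $f^\flat=\chi e^mf$ as a function on $\R_+\times\bo$. The sign $\asymp$ denotes a two-sided inequality with constants independent of $h$ and of the functions involved.

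\begin{lemma}\label{lem_sp}
The space $C^\infty(\bar\Omega)$ is dense in $X$, $X'$ and $Z$. For $f\in L^2$,
\[
\|f\|_{X'}^2\asymp\|f\|_{H^{-1}}^2+\sum_hh^2\|\Pi_hf^\flat\|_-^2,\qquad
\|f\|_Z^2\asymp\|f\|^2+\sum_h\|\Pi_hf^\flat\|_-^2 .
\]
\end{lemma}

\begin{proof}
Let $X_0$ be the space on $\R_+\times\bo$ with the squared norm $\|v'\|^2+\|r^{1/2}R_0^{1/2}v\|^2$. On the eigenspace of $R_0$ with eigenvalue $\lambda^2$, this is $\lambda^2\|v\|_+^2$ with $1/\lambda$ in place of $h$. Comparable values of $h$ give comparable norms. Therefore,
\begin{equation}\label{X0}
\|v\|_{X_0}^2\asymp\sum_hh^{-2}\|\Pi_hv\|_+^2,\qquad \|v\|_{X_0'}^2\asymp\sum_hh^2\|\Pi_hv\|_-^2.
\end{equation}
In particular, $X_0\subset L^2$ by \eqref{airy}.

On functions supported in $r\le r_1$, multiplication by $e^m$ identifies the $X$ norm with the $X_0$ norm, up to equivalence. Inserting a larger cutoff in the pairing, we see that it also identifies the dual norms. Next, $1-\chi$ maps $X$ to $H^1(\Omega)$, hence $H^{-1}$ to $X'$. This proves the first equivalence.

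For the second one, note that $e^mV_jf-W_jf^\flat$ is bounded in $L^2$ by $C\|f\|$. Pseudodifferential operators of order zero on $\bo$ are bounded on $X_0$ and on $X_0'$. The operators $W_jR_0^{-1/2}$ have order zero, and $R_0^{1/2}=A_0+\sum A_jW_j$ with $A_0$, $A_j$ of order zero. Thus
\[
\|f\|_Z\asymp\|f\|+\|R_0^{1/2}f^\flat\|_{X_0'},
\]
and we apply \eqref{X0}.

Finally, write $f=(1-\chi)f+e^{-m}f^\flat$, and truncate the expansion of $f^\flat$ in the eigenfunctions of $R_0$. The truncations converge in $X$ if $f\in X$, and in $Z$ if $f\in Z$. On each of the finitely many remaining pieces, the $X$ norm is equivalent to the $H^1$ norm, and the $Z$ norm to the $L^2$ norm. Hence the pieces can be approximated by smooth functions. Density in $X'$ follows because $L^2$ is dense there.
\end{proof}

Since $H^1(\Omega)\times L^2\subset\cF$, the data of the elementary waves are dense in $\cF$.

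\begin{remark}\label{rem_sob}
By \eqref{airy} and \eqref{X0},
\[
H^1(\Omega)\subset X\subset H^{2/3}(\Omega),
\]
and the functions in $X$ have traces in $H^{1/3}(\bo)$. The functions $\chi(\lambda^{2/3}r)e_\lambda(y)$ with $R_0e_\lambda=\lambda^2e_\lambda$ show that the exponents $2/3$ and $1/3$ are optimal. Away from $\bo$, the space $X$ coincides with $H^1$. Thus $X$ is none of the spaces $H^s(\Omega)$.
\end{remark}

\section{Sharp stability. Relation to boundary control}

\subsection{Stability}
When $\bo$ is strictly convex, the generalized geodesics are of two kinds, see \cite[\S24.3]{Ho}. The \emph{broken rays} are geodesics that reflect transversely whenever they meet $\bo$. The \emph{gliding rays} are the geodesics of $\bo$. We call both \emph{rays}, and we give them unit speed.

\begin{definition}
The pair $(\Gamma,T)$ satisfies the geometric control condition if for every ray $\gamma$ there is $t\in(0,T)$ with $\gamma(t)\in\Gamma$.
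\end{definition}

There are no diffractive points in our situation, so this is the condition of Bardos, Lebeau and Rauch. We use their theorem in the following form, see \cite[Theorem~3.8 and Section~4]{BLR}, and also \cite{AM}. \emph{If the geometric control condition holds, then all elementary waves satisfy}
\begin{equation}\label{BLR}
\|\mathbf f\|_{\cH}\le C\|\Lambda\mathbf f\|_{L^2(\Gamma_T)}.
\end{equation}
\emph{If some ray stays away from $\bar\Gamma$ for $0\le t\le T$, then \eqref{BLR} fails} \cite[Theorem~3.2]{BLR}.

Our main result replaces \eqref{BLR} by an equivalence. Note that the trace of $u$ is defined for every $\mathbf f\in\cH$, by Lemma~\ref{lem_weak} below.

\begin{theorem}\label{thm_st}
Let $\bo$ be strictly convex.

(a) $\mathbf U(t)$ is a strongly continuous group on $\cF$, and for every $T>0$,
\[
\|u\|_{L^2((0,T)\times\bo)}\le C_T\|\mathbf f\|_{\cF}.
\]

(b) Let $(\Gamma,T)$ satisfy the geometric control condition, and let $\mathbf f\in\cH$. Then $\Lambda\mathbf f\in L^2(\Gamma_T)$ if and only if $\mathbf f\in\cF$, and
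\begin{equation}\label{equiv}
C^{-1}\|\mathbf f\|_{\cF}\le\|\Lambda\mathbf f\|_{L^2(\Gamma_T)}\le C\|\mathbf f\|_{\cF}.
\end{equation}
\end{theorem}

In other words, Lions' space $F$ is $Z\times X'$. The proof is given in sections~\ref{sec_red} and~\ref{sec_airy}.

\begin{remark}
One consequence does not involve the new spaces. Under the assumptions of (b), for every $T'>0$,
\[
\|u\|_{L^2((0,T')\times\bo)}\le C_{T'}\|u\|_{L^2(\Gamma_T)}.
\]
Thus the partial data determine the complete data with no loss of derivatives. Another consequence is that the Neumann eigenfunctions, $P\phi=\lambda^2\phi$ with $\lambda\ge1$, satisfy $\|\phi\|_{L^2(\Gamma)}\asymp\lambda\|\phi\|_{X'}$.
\end{remark}

\subsection{The reachable space}
For $\psi\in L^2((0,T)\times\bo)$, consider
\begin{equation}\label{control}
\left\{
\begin{array}{rcll}
(\partial_t^2+P)z&=&0&\text{in }(0,T)\times\Omega,\\
\partial_\nu z|_{(0,T)\times\bo}&=&\psi,\\
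(z,\partial_tz)|_{t=0}&=&\mathbf z_0.
\end{array}
\right.
\end{equation}
As usual, $\mathbf z=(z,z_t)$ is defined by transposition. Set $[\mathbf z,\mathbf u]=(z_t,u)-(z,u_t)$. We require that
\begin{equation}\label{transp}
[\mathbf z(t),\mathbf u(t)]=[\mathbf z_0,\mathbf u(0)]+\int_0^t\!\!\int_{\bo}\psi\bar u\,\d S\,\d s
\end{equation}
for all elementary waves $u$. For smooth solutions, this is Green's formula. Let $\mathcal R_T(\Gamma)$ be the set of all $\mathbf z(T)$ obtained with $\mathbf z_0=0$ and with $\psi\in L^2(\Gamma_T)$, extended by zero.

\begin{theorem}\label{thm_c}
Let $\bo$ be strictly convex.

(a) For $\mathbf z_0\in X\times Y$ and $\psi\in L^2((0,T)\times\bo)$, we have $\mathbf z\in C([0,T];X\times Y)$, and
\[
\max_{0\le t\le T}\|\mathbf z(t)\|_{X\times Y}\le C_T\left(\|\mathbf z_0\|_{X\times Y}+\|\psi\|_{L^2}\right).
\]

(b) If $(\Gamma,T)$ satisfies the geometric control condition, then
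\[
\mathcal R_T(\Gamma)=X\times Y.
\]
The least norm of a control producing a given state is equivalent to the norm of that state in $X\times Y$. Any state in $X\times Y$ can be steered to any other one in time $T$.
\end{theorem}

\begin{proof}
The form $[\cdot,\cdot]$ identifies $X\times Y$ with the dual of $\cF$. By Theorem~\ref{thm_st}(a), the right-hand side of \eqref{transp} is bounded by
\[
C(\|\mathbf z_0\|_{X\times Y}+\|\psi\|)\|\mathbf u(t)\|_{\cF}.
\]
This gives the estimate in (a). If $\mathbf z_0\in H^1\times L^2$ and $\psi\in C_0^\infty((0,T)\times\bo)$, then $\mathbf z$ is continuous with values in $H^1\times L^2$. Continuity in general follows by density.

Now let $\mathbf z_T\in X\times Y$. By Theorem~\ref{thm_st},
\[
|[\mathbf z_T,\mathbf u(T)]|\le C\|\mathbf z_T\|_{X\times Y}\|u\|_{L^2(\Gamma_T)}.
\]
The Riesz theorem gives $\psi\in L^2(\Gamma_T)$ with $\|\psi\|\le C\|\mathbf z_T\|_{X\times Y}$, such that $[\mathbf z_T,\mathbf u(T)]=\int_{\Gamma_T}\psi\bar u$ for all elementary $u$. This control steers $0$ to $\mathbf z_T$. The remaining statements follow from (a) and linearity.
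\end{proof}

By Remark~\ref{rem_sob}, part (a) contains the $H^{2/3}$ regularity theorem of \cite{Ta} in the strictly convex case. Part (b) shows that $X\times Y$ cannot be replaced in (a) by any smaller space.

\section{Reduction to the boundary layer and proof of Theorem~\ref{thm_st}}\label{sec_red}

In this section and in the next one, $\bo$ is strictly convex.

\subsection{A weak trace estimate}
The following bound takes care of the lower order terms.

\begin{lemma}\label{lem_weak}
For every Neumann wave, $\|u\|_{L^2((0,1);H^{-1}(\bo))}\le C\|\mathbf f\|_{\cH}$.
\end{lemma}

\begin{proof}
It is enough to consider elementary waves. Write $f_2=a+f_2^\perp$, where $a$ is constant and $f_2^\perp$ has mean zero. Then $u=\partial_t\tilde u+at$, where $\tilde u$ is the wave with data $(-P_N^{-1}f_2^\perp,f_1)$. Those data are bounded in $H^1\times L^2$ by $C\|\mathbf f\|_{\cH}$.

Set $v=R_0^{-1/2}(\chi\tilde u)$. Then $v_r=0$ at $r=0$. The operator $P+\partial_r^2$ is of first order in $r$ and of second order in $y$, with no mixed derivatives. Hence $v_t$, $v_r$ and $v_{tt}-v_{rr}$ are bounded in $L^2(\R_+;H)$ by $C\|\mathbf f\|_{\cH}$, for $0\le t\le1$. The lemma follows from the identity
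\[
\frac12\int_0^1\|v_t|_{r=0}\|_H^2\,\d t=\Re\int_0^1(v_{tt}-v_{rr},v_r)\,\d t-\Re(v_t,v_r)\Big|_{t=0}^{t=1}.\qedhere
\]
\end{proof}

\subsection{The model equation}
In the normal coordinates,
\[
e^mPe^{-m}=-\partial_r^2+R_0+rR_1(r)+q(y),
\]
compare with \cite[Section~2]{BHT}. Here $q$ is a smooth function, and $R_1(r)$ is a smooth family of second order differential operators on $\bo$. Its principal symbol is $k_1=(|\eta|_r^2-|\eta|^2)/r$, and $k_1=k_0>0$ at $r=0$.

We replace $h^2R_0$ and $h^2R_1$ by bounded positive operators. Let $\kappa\in C_0^\infty((1/16,16))$ satisfy $0\le\kappa\le1$, with $\kappa=1$ on $[1/8,8]$. Let $\rho\in C_0^\infty([0,2))$ be real and equal to $1$ on $[0,1]$. Set
\begin{align*}
s(\lambda)&=1+\kappa(\lambda)(\lambda-1),\\
k(r,y,\eta)&=1+\kappa(|\eta|^2)\big(k_0+\rho(r/r_1)(k_1-k_0)-1\big).
\end{align*}
Both $k$ and $\partial_r(rk)$ differ from $k|_{r=0}$ by $O(r_1)$, uniformly for $r\ge0$. We fix $r_1$ so small that both have a positive lower bound. For $h\le h_0$, define
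\[
S=s(h^2R_0),\qquad K(r)=\Id+\Re\Op_h(k-1),\qquad J(r)=\partial_r(rK(r)).
\]
Here $\Op_h$ is a semiclassical quantization on $\bo$, and $\Re A=(A+A^*)/2$. For the finitely many $h>h_0$, set $S=K=J=\Id$.

We use the standard semiclassical calculus \cite[Chapters~4 and~14]{Zw}. In particular, $S$ and $\Pi_h$ are pseudodifferential operators with principal symbols $s(|\eta|^2)$ and $\varphi(|\eta|^2)$. By the G\aa rding inequality, we can choose $h_0$ and $c_0>0$ so that, uniformly in $h$ and $r$,
\begin{equation}\label{hyp}
\begin{gathered}
S,\ K,\ J,\ \partial_rK,\ \partial_rJ=O(1),\qquad [S,K]=O(h),\\
S,\ K,\ J,\ \Re(SK),\ \Re(JK)\ge c_0.
\end{gathered}
\end{equation}

The \emph{Airy operator}
\[
\ell=-h^2\partial_r^2+rK(r):N\to N'
\]
is defined by the form $\|hv'\|^2+(rKv,v)$, that is, with the Neumann condition at $r=0$. It is an isomorphism, and
\[
(\ell v,v)\asymp\|v\|_+^2\asymp\|\ell v\|_-^2.
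\]
The model equation is
\begin{equation}\label{model}
(h^2\partial_t^2+S+\ell)w=hF,\qquad w\in C^\infty(\R;N).
\end{equation}

\begin{lemma}\label{lem_red}
Let $u$ be an elementary wave. Then $w_h=\Pi_hu^\flat$ solves \eqref{model} with a source $F_h$ satisfying
\begin{equation}\label{Fsum}
\sum_h\|F_h(t)\|_-^2\le C\|u(t)\|_{L^2(\Omega)}^2+C\|u(t)\|_{H^{-1/3}(\bo)}^2.
\end{equation}
\end{lemma}

\begin{proof}
At $r=0$, we have $u^\flat=u$ and $\partial_ru^\flat=\beta u$, where $\beta=\partial_rm|_{r=0}$. A direct computation gives
\begin{align*}
F_h={}&-2h\partial_r\Pi_h(\chi'e^mu)+h\Pi_h(\chi''e^mu-qu^\flat)+h^{-1}(S-h^2R_0)\Pi_hu^\flat\\
&+rB_hu^\flat-h\delta(r)\Pi_h(\beta u|_{\bo}),
\end{align*}
where $B_h=h^{-1}(K\Pi_h-h^2\Pi_hR_1)$.

We estimate the five terms in $N'$, using \eqref{airy'} and the line following it. The first one is bounded by $2\|\Pi_h(\chi'e^mu)\|$, and the second one by $Ch^{2/3}\|u\|$. The third one vanishes for $h\le h_0$. For $r\le r_1$, the principal symbols of $K\Pi_h$ and $h^2\Pi_hR_1$ agree. Hence $B_h=O(1)$ and $B_h(\Id-\tilde\Pi_h)=O(h)$, so the fourth term is bounded by $C\|\tilde\Pi_hu^\flat\|+Ch\|u\|$. For the finitely many $h>h_0$, the third and the fourth terms are $O(\|u\|)$. The last term is bounded by $Ch^{1/3}\|\Pi_h(\beta u|_{\bo})\|_H$. Summing the squares, we get \eqref{Fsum}.
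\end{proof}

For a solution of \eqref{model}, set
\[
E(t)=\|h\partial_tw(t)\|_-^2+\|w(t)\|_-^2+\|w(t)\|^2.
\]
If $E_h$ is this quantity for $w_h$, then Lemma~\ref{lem_sp} says that
\begin{equation}\label{Esum}
\|\mathbf u(t)\|_{\cF}^2\asymp\|\mathbf u(t)\|_{\cH}^2+\sum_hE_h(t).
\end{equation}
The next three lemmas concern solutions of \eqref{model}. Their constants do not depend on $h$. We prove them in section~\ref{sec_airy}.

\begin{lemma}\label{lem_en}
There is $C_0$ such that for all $t$ and $t'$,
\[
E(t)\le Ce^{C_0|t-t'|}E(t')+C\left|\int_{t'}^te^{C_0|t-s|}\|F(s)\|_-^2\,\d s\right|.
\]
\end{lemma}

\begin{lemma}\label{lem_tr}
Let $w$ be a Schwartz function of $t$ with values in $N$. Take all norms in $L^2(\R)$ with respect to $t$, and set $M=\|w\|_-+\|F\|_-$. Then
\[
C^{-1}\|w\|_-^2-CM\left(\|w\|+h^{2/3}M\right)\le\|w|_{r=0}\|^2\le CM\left(M+\|w\|\right).
\]
\end{lemma}

\begin{lemma}\label{lem_main}
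Let $\zeta\in C_0^\infty((0,T)\times\bo)$, and assume that $\zeta(t,\gamma(t))\not\equiv0$ for every gliding ray $\gamma$. Then there are $C$ and $h_1>0$ with the following property. If $h\le h_1$, $w=\tilde\Pi_hw$, and $w=0$ for $r>r_1$, then
\[
E(0)\le C\int_0^T\left(\|\zeta w|_{r=0}\|_H^2+\|w\|^2+\|F\|_-^2\right)\d t.
\]
\end{lemma}

\subsection{Proof of Theorem~\ref{thm_st}}
In the first three steps, $u$ is elementary.

(i) By \eqref{Fsum} and interpolation, for every $\eps>0$,
\[
\sum_h\|F_h\|_-^2\le\eps\|u\|_{L^2(\bo)}^2+C_\eps\|u\|_{H^{-1}(\bo)}^2+C\|u\|_{L^2(\Omega)}^2.
\]
Let $\omega(t)=\exp(-(C_0+1)\sqrt{1+t^2}/2)$, and set
\[
I=\int_\R\omega^2\|u\|_{L^2(\bo)}^2\,\d t<\infty.
\]
Apply Lemma~\ref{lem_weak} on each unit interval. Since $\mathbf U(t)$ grows at most linearly on $\cH$, we get
\begin{equation}\label{Fsmall}
\sum_h\int_\R\omega^2\|F_h\|_-^2\,\d t\le\eps I+C_\eps\|\mathbf f\|_{\cH}^2.
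\end{equation}

(ii) We prove (a). The function $\omega w_h$ solves \eqref{model} with the source $\omega F_h+2\omega'h\partial_tw_h+h\omega''w_h$, and $|\omega'|+|\omega''|\le C\omega$. The upper bound in Lemma~\ref{lem_tr}, followed by Lemma~\ref{lem_en}, gives
\[
\|\omega w_h|_{r=0}\|^2\le C\int_\R\omega^2\left(E_h+\|F_h\|_-^2\right)\d t\le CE_h(0)+C\int_\R\omega^2\|F_h\|_-^2\,\d t.
\]
The left-hand sides add up to $I$. By \eqref{Esum}, and by \eqref{Fsmall} with a small $\eps$,
\begin{equation}\label{Ibound}
I\le C\|\mathbf f\|_{\cF}^2.
\end{equation}
Now Lemma~\ref{lem_en}, \eqref{Esum} and \eqref{Fsmall} show that $\|\mathbf u(t)\|_{\cF}\le C_T\|\mathbf f\|_{\cF}$ for $|t|\le T$. The elementary waves are continuous with values in $\cF$, and their data are dense. This proves (a).

(iii) Assume the geometric control condition. The gliding rays form a compact family, so there is $\zeta\in C_0^\infty(\Gamma_T)$ as in Lemma~\ref{lem_main}. We apply that lemma to $w_h$ for $h\le h_1$. For each of the finitely many $h>h_1$, we have $E_h(0)\le C\|\mathbf f\|_{\cH}^2$, because $v\mapsto\chi e^{-m}\Pi_hv$ maps $N$ to $H^1(\Omega)$.

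The commutator $[\zeta,\Pi_h]$ is $O(h^{2/3})$ from $H^{-1/3}(\bo)$ to $H$. Hence, for each $t$,
\[
\sum_h\|\zeta\Pi_hu\|_H^2\le2\|\zeta u\|_H^2+C\|u\|_{H^{-1/3}(\bo)}^2.
\]
We estimate the last term as in (i), and we sum over $h$. With \eqref{Esum} and \eqref{Fsmall}, this gives
\[
\|\mathbf f\|_{\cF}^2\le C\|\Lambda\mathbf f\|_{L^2(\Gamma_T)}^2+C\eps I+C_\eps\|\mathbf f\|_{\cH}^2.
\]
For small $\eps$, the middle term is absorbed by \eqref{Ibound}. The last term is estimated by \eqref{BLR}. This proves \eqref{equiv} for elementary waves, and by density for all $\mathbf f\in\cF$.

(iv) Let $\mathbf f\in\cH$ and $\Lambda\mathbf f\in L^2(\Gamma_T)$. The set of all rays on $[0,T]$ is compact \cite[\S24.3]{Ho}, so $(\Gamma,T-2\delta)$ satisfies the geometric control condition for some $\delta>0$. Let $u_\eps$ be a mollification of $u$ in $t$ at a scale $\eps<\delta$. It is a Neumann wave with data in $H^1\times L^2\subset\cF$. Its trace is bounded in $L^2((\delta,T-\delta)\times\Gamma)$, uniformly in $\eps$. By (iii), $\mathbf u_\eps(\delta)$ is bounded in $\cF$. Since it converges to $\mathbf u(\delta)$ in $\cH$, we get $\mathbf u(\delta)\in\cF$. Then $\mathbf f\in\cF$ by (a). \qed

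\section{The Airy operator and proof of the main lemmas}\label{sec_airy}

Let $w$ solve \eqref{model}. We set
\[
v=\ell^{-1}w,\qquad \sigma=-h^2\partial_t^2-S.
\]
Then $\|v\|_+\asymp\|w\|_-$, and $(w,v)\asymp\|w\|_-^2$. We begin with two properties of $v$.

First,
\begin{equation}\label{rv}
\|rv\|\le C\|w\|.
\end{equation}
To see this, pair $\ell v=w$ with $r_Rv$, where $r_R=\min(r,R)$, and take the real part. We obtain
\[
c_0\|r_Rv\|^2\le\|w\|\,\|r_Rv\|+h\|hv'\|\,\|v\|.
\]
By \eqref{airy} and \eqref{airy'}, the last term is at most $Ch^{2/3}\|w\|_-^2\le C\|w\|^2$. Letting $R\to\infty$, we get \eqref{rv}. It follows that $v\in H^2(\R_+;H)$ and $v'|_{r=0}=0$. The same is true for $\sigma v$, and this justifies the integrations by parts below.

Second, \eqref{model} reads $\sigma w=\ell w-hF$, and $\ell\sigma-\sigma\ell=r[S,K]$. Therefore,
\begin{equation}\label{G}
\sigma v=w-hG,\qquad G:=\ell^{-1}\left(F-h^{-1}r[S,K]v\right).
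\end{equation}
The factor $r$ in the commutator is what makes the method work. Together with \eqref{airy'} and \eqref{hyp}, it gives
\begin{equation}\label{Gb}
\|G\|_+\le C\left(\|F\|_-+\|w\|_-\right).
\end{equation}

\begin{proof}[Proof of Lemma~\ref{lem_en}]
Let
\[
\tilde E=(hw_t,hv_t)+\Re(Sw,v)+\|w\|^2.
\]
We have $\Re(Sw,v)=(Shv',hv')+\Re(rSKv,v)\asymp\|v\|_+^2$ by \eqref{hyp}. Thus $\tilde E\asymp E$. Using \eqref{model} and $(\ell w,v_t)=(w,w_t)$, we find
\begin{align*}
\partial_t\tilde E&=2\Re(F,hv_t)+\Re(Sw_t,v)-\Re(Sw,v_t)\\
&=2\Re(F,hv_t)+\Re(r[K,S]v,v_t).
\end{align*}
The last term is $O(\|v\|_+\|hv_t\|_+)$. Hence $|\partial_t\tilde E|\le C_0\tilde E+C\|F\|_-^2$, and Gronwall's inequality applies.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem_tr}]
All pairings now include integration in $t$. Put
\[
p=\sigma v,\qquad \mathcal E=M\left(\|w\|+h^{2/3}M\right).
\]
By \eqref{G}, \eqref{Gb} and \eqref{airy},
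\begin{equation}\label{pw}
\|p-w\|\le Ch^{2/3}M,\qquad \|(p-w)|_{r=0}\|\le Ch^{1/3}M.
\end{equation}
We compute the trace of $p$ using both of its expressions, $p=\sigma v$ and $p=\ell v-hG$:
\begin{equation}\label{rellich}
\|p|_{r=0}\|^2=-2\Re(p',p)=2h^2\Re(\sigma v',v'')-2\Re(\sigma v',rKv)+2\Re(hp',G).
\end{equation}

The first term on the right is the integral in $r$ of $h^2\partial_r(\sigma v',v')_{L^2(\R\times\bo)}$. It vanishes because $v'|_{r=0}=0$.

For the second term, we integrate $\partial_r(\sigma v,rKv)_{L^2(\R\times\bo)}$ over $\R_+$. There is no boundary contribution, and $[K,\sigma]=[S,K]$. We get
\[
-2\Re(\sigma v',rKv)=\Re(p,Jv)+\Re(r[S,K]v,v').
\]
The last term is $O(\|rv\|\,\|hv'\|)=O(\mathcal E)$, by \eqref{rv}. Next, $(p,Jv)=(\ell v,Jv)-h(G,Jv)$, and
\[
h|(G,Jv)|\le Ch^{1/3}M\|w\|_-\le CM\|w\|.
\]
Finally,
\[
\Re(\ell v,Jv)=Q+h\Re(hv',(\partial_rJ)v),\qquad Q:=(Jhv',hv')+\Re(rJKv,v).
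\]
The term with $\partial_rJ$ is $O(h^{2/3}M^2)$. By \eqref{hyp}, $Q\asymp\|v\|_+^2\asymp\|w\|_-^2$.

The third term in \eqref{rellich} equals
\[
-2\Re(p,hG')-2h\Re(p|_{r=0},G|_{r=0})=O\left(\mathcal E+h^{1/3}M\|p|_{r=0}\|\right).
\]

Altogether,
\[
\big|\,\|p|_{r=0}\|^2-Q\,\big|\le\tfrac12\|p|_{r=0}\|^2+C\mathcal E.
\]
Together with \eqref{pw}, this proves both inequalities.
\end{proof}

For the last lemma, we argue by contradiction with semiclassical measures, following the strategy of \cite{Le,BG}. Here the measure is attached to the norm $\|\cdot\|_-$ rather than to the energy, and it lives on the cotangent bundle of the boundary.

\begin{proof}[Proof of Lemma~\ref{lem_main}]
If the lemma is false, there are solutions along a sequence $h\to0$ with $E(0)=1$ and
\begin{equation}\label{contr}
\|\zeta w|_{r=0}\|+\|w\|+\|F\|_-\to0.
\end{equation}
In this proof, norms and pairings include integration over $t\in(0,T)$. By Lemma~\ref{lem_en},
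\begin{equation}\label{Elow}
C^{-1}\le E(t)\le C,\qquad 0\le t\le T.
\end{equation}
Thus $\|v\|_+$, $\|hv_t\|_+$ and $\|G\|_+$ are bounded. By \eqref{rv}, \eqref{G} and \eqref{airy},
\begin{equation}\label{small}
\|rv\|\to0,\qquad\|\sigma v\|\to0.
\end{equation}

(i) \emph{The measure.} For $a\in C_0^\infty(T^*((0,T)\times\bo))$, let $A$ be a semiclassical quantization of $a$ in the variables $(t,y)$, with a compactly supported kernel. The functions $hv'$ and $r^{1/2}v$ are bounded in $L^2$. After passing to a subsequence, there are non-negative Radon measures $\nu_1$ and $\nu_2$ such that
\[
(Ahv',hv')\to\int a\,\d\nu_1,\qquad(Arv,v)\to\int a\,\d\nu_2.
\]
See \cite[Theorem~5.2]{Zw}; the proof is the same for functions with values in $L^2(\R_+)$, since $A$ does not act on $r$. We have $(Aw,v)=(Ahv',hv')+(ArKv,v)$ and $K(r)-K(0)=O(r)$. By \eqref{small},
\begin{equation}\label{nu}
(Aw,v)\to\int a\,\d\nu,\qquad\nu:=\nu_1+k|_{r=0}\,\nu_2.
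\end{equation}
Note that $\nu_2\le C\nu$.

Since $w=\tilde\Pi_hw$, we have $|\eta|^2\in\supp\tilde\varphi$ on $\supp\nu$. Near that set, the symbol of $\sigma$ is $\sigma_0=\tau^2-|\eta|^2$. Also, $(\sigma Aw,v)=(Aw,\sigma v)\to0$. Therefore $\sigma_0=0$ on $\supp\nu$. On this characteristic set, the integral curves of the Hamilton field $H_{\sigma_0}$ project onto the curves $(t,\gamma(t))$, where $\gamma$ is a gliding ray.

(ii) \emph{The measure vanishes where $\zeta\ne0$.} The function $\zeta w$ solves \eqref{model} with the source
\[
\zeta F+2\zeta_thw_t+h\zeta_{tt}w+h^{-1}[S,\zeta]w+h^{-1}r[K,\zeta]w.
\]
This source is bounded in $\|\cdot\|_-$; for the last term we use that $r\le r_1$ on $\supp w$. The lower bound in Lemma~\ref{lem_tr} and \eqref{contr} give $\|\zeta w\|_-\to0$. If $a$ is supported where $\zeta\ne0$, then $A=A_1\zeta+O(h)$ with $A_1$ bounded. Hence $(Aw,v)\to0$.

(iii) \emph{Propagation.} We use $\sigma w=\ell w-hF$ and \eqref{G} to write
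\[
([\sigma,A]w,v)=(Aw,\ell v-hG)-(A(\ell w-hF),v).
\]
Since $[\ell,A]=r[K,A]$, this gives
\begin{equation}\label{comm}
h^{-1}([\sigma,A]w,v)=(h^{-1}[K,A]w,rv)+(AF,v)-(Aw,G).
\end{equation}
The left-hand side tends to $-\ii\int H_{\sigma_0}a\,\d\nu$. The first two terms on the right tend to zero, by \eqref{contr} and \eqref{small}. For the third one, note that
\[
\ell^{-1}Aw=Av+\ell^{-1}r[A,K]v=Av+O(h)\quad\text{in }\|\cdot\|_+.
\]
Also, $[S,K(r)-K(0)]=O(hr)$. The formula for $G$ now shows that
\[
-(Aw,G)=\left(Av,\,rh^{-1}[S,K(0)]v\right)+o(1)\to\int ab\,\d\nu_2,
\]
where $b$ is the principal symbol of the adjoint of $h^{-1}[S,K(0)]$. That symbol is bounded. We have proved that
\[
\left|\int H_{\sigma_0}a\,\d\nu\right|\le C\int|a|\,\d\nu.
\]

Let $\Phi_s$ be the flow of $H_{\sigma_0}$. Apply the last inequality to $a\circ\Phi_s$ with $a\ge0$, for as long as its support stays in $0<t<T$. By Gronwall's inequality, if $\int a\circ\Phi_s\,\d\nu$ vanishes for one such $s$, then it vanishes for all of them. Thus $\supp\nu$ is invariant under the flow in $0<t<T$. Every integral curve in it passes over a point where $\zeta\ne0$. By (ii), $\nu=0$.

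(iv) \emph{The contradiction.} Let $0\not\equiv\omega\in C_0^\infty((0,T))$ be real. Choose $\vartheta\in C_0^\infty(\R)$ with $\vartheta(\tau)=1$ for $\tau^2\le1+\sup s$, and let $\Theta=\vartheta(hD_t)$. The operator $\omega\Theta\omega\tilde\Pi_h$ is of the type considered in (i). Hence $(\Theta\omega w,\omega v)\to0$.

The operator $(\Id-\Theta)\sigma^{-1}$, defined by the joint functional calculus of $hD_t$ and $S$, is uniformly bounded. Therefore, by \eqref{airy} and \eqref{small},
\[
\|(\Id-\Theta)\omega v\|\le C\|\sigma(\omega v)\|\le C\|\sigma v\|+Ch\|hv_t\|+Ch^2\|v\|\to0.
\]
It follows that $\|\omega w\|_-^2\asymp(\omega w,\omega v)\to0$. Pairing \eqref{model} with $\omega^2v$, we also get
\[
(\omega hw_t,\omega hv_t)=(S\omega w,\omega v)+\|\omega w\|^2-h(F,\omega^2v)-2h(hw_t,\omega\omega'v)\to0.
\]
Thus $\int\omega^2E\,\d t\to0$, which contradicts \eqref{Elow}.
\end{proof}

\section{Filtered time reversal}

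We return to tomography. The wave is now even in $t$, so it is enough that every ray reaches $\Gamma$ for some $|t|<T$. This is the stability condition of \cite{SY}, imposed on all of $\bar\Omega$.

For $\psi\in L^2(\Gamma_T)$, extended by zero, solve
\[
\left\{
\begin{array}{rcll}
(\partial_t^2+P)z&=&0&\text{in }(0,T)\times\Omega,\\
\partial_\nu z|_{(0,T)\times\bo}&=&\psi,\\
z(T)=\partial_tz(T)&=&0,
\end{array}
\right.
\]
and define the time reversal by $\mathcal A\psi=z(0)$. By Theorem~\ref{thm_c}(a), $\mathcal A$ maps $L^2(\Gamma_T)$ to $X$. The filter is the differential operator
\[
L=(\chi\partial_r)^*(\chi\partial_r)+\nabla^*r\nabla+1,
\]
understood in the sense of the form \eqref{X}. Near $\bo$ it is an operator of Tricomi type, and it is the Riesz isomorphism $X\to X'$. Finally, set $\Lambda_1\phi=\Lambda(0,\phi)$.

\begin{theorem}\label{thm_rec}
Let $\bo$ be strictly convex, and let every ray meet $\Gamma$ for some $|t|<T$.

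(a) For $f\in L^2$, we have $\Lambda f\in L^2(\Gamma_T)$ if and only if $f\in Z$. For $f\in H^1(\Omega)$, we have $\partial_t\Lambda f\in L^2(\Gamma_T)$ if and only if $P_Nf\in X'$. Moreover,
\[
\|\Lambda f\|_{L^2(\Gamma_T)}\asymp\|f\|_Z,\qquad\|\partial_t\Lambda f\|_{L^2(\Gamma_T)}\asymp\|P_Nf\|_{X'}.
\]

(b) For $0<\alpha<2\|\Lambda_1\|_{X'\to L^2}^{-2}$, the operator $\mathcal K=\Id-\alpha L\mathcal A\Lambda_1$ has norm less than one on $X'$. For every $f\in H^1(\Omega)$ with $\partial_t\Lambda f\in L^2(\Gamma_T)$,
\begin{equation}\label{series}
P_Nf=-\alpha\sum_{j=0}^\infty\mathcal K^jL\mathcal A\,\partial_t\Lambda f,
\end{equation}
and the series converges exponentially in $X'$.
\end{theorem}

\begin{proof}
The waves with data $(f,0)$ and $(0,\phi)$ are even and odd in $t$, respectively. Also, $\partial_t\Lambda f=-\Lambda_1P_Nf$. Thus (a) follows from Theorem~\ref{thm_st} on the interval $(-T,T)$, and so does $\|\Lambda_1\phi\|\asymp\|\phi\|_{X'}$.

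By \eqref{transp}, $(\mathcal A\psi,\phi)=(\psi,\Lambda_1\phi)_{L^2(\Gamma_T)}$. Hence $L\mathcal A$ is the Hilbert space adjoint of $\Lambda_1:X'\to L^2(\Gamma_T)$. The operator $L\mathcal A\Lambda_1$ is therefore self-adjoint on $X'$, with spectrum in $[C^{-1},\|\Lambda_1\|^2]$. This gives $\|\mathcal K\|<1$. It remains to invert the identity $(\Id-\mathcal K)P_Nf=-\alpha L\mathcal A\,\partial_t\Lambda f$.
\end{proof}

One recovers $f$ from \eqref{series} by solving a Neumann problem. The additive constant is fixed by $\Lambda f$, since $\Lambda1=1$. If $\partial_t\Lambda f$ is replaced by arbitrary noisy data in $L^2(\Gamma_T)$, the series converges at the same rate to the least squares solution.

\begin{remark}
The series \eqref{series} is a Landweber iteration, a method applied to this model in \cite{SY2}. The new element is the filter. In the energy space, $L$ would be replaced by $P_N+1$. The corresponding normal operator is unbounded, by Theorem~\ref{thm_st}, because $X'\ne H^{-1}$.
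\end{remark}

\section{Geometric optics and the role of convexity}

In this section, $\Omega$ is any smooth bounded connected domain. The definitions of $X$, $Y$ and $\mathcal R_T(\Gamma)$, and Lemma~\ref{lem_sp}, did not use convexity. We show that the assumptions of Theorem~\ref{thm_c}(b) are necessary, up to the usual distinction between $\Gamma_T$ and its closure.

\begin{theorem}\label{thm_nec}
Assume that $\mathcal R_T(\Gamma)=X\times Y$ for some $\Gamma$ and $T$. Then $\bo$ is strictly convex, and every ray meets $\bar\Gamma$ for some $t\in[0,T]$.
\end{theorem}

\begin{proof}
(i) By \eqref{transp}, the map $\psi\mapsto\mathbf z(T)$ from $L^2(\Gamma_T)$ onto $X\times Y$ has a closed graph. Its adjoint is therefore bounded above and below. This means that $\|u\|_{L^2(\Gamma_T)}\asymp\|\mathbf u(T)\|_{\cF}$ for elementary waves. Reversing the time, we also get $\|u\|_{L^2(\Gamma_T)}\asymp\|\mathbf u(0)\|_{\cF}$. For $0\le t\le T$, it follows that
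\[
\|\mathbf u(t)\|_{\cF}\le C\|u\|_{L^2(\Gamma_{2T})}\le C\|\mathbf u(0)\|_{\cF}+C\|\mathbf u(T)\|_{\cF}\le C\|\mathbf u(0)\|_{\cF}.
\]
By time reversal and duality, $\mathbf U(t)$ is uniformly bounded on $X\times Y$ for $|t|\le T$.

(ii) Let $\gamma:[0,t_0]\to\Omega$ be a short unit speed geodesic in the interior of the set where $\chi=1$. Write $r(t)=r(\gamma(t))$, and assume that $|\dot r(0)|\le1/2$. We claim that
\begin{equation}\label{class}
\dot r(t_0)^2+r(t_0)\le C\left(\dot r(0)^2+r(0)\right),
\end{equation}
with $C$ independent of $\gamma$.

Let $\phi$ solve $|\nabla\phi|=1$ near $\gamma$, with $\nabla\phi=\dot\gamma$ on $\gamma$. Let $a(t,x)$ solve the corresponding transport equation, with $a(t,\cdot)$ supported in a small neighborhood of $\gamma(t)$ in $\Omega$, and with $\|a(t,\cdot)\|=1$. Set
\[
z_\lambda=\lambda^{-1}e^{\ii\lambda(\phi-t)}a.
\]
Then $(\partial_t^2+P)z_\lambda=O(\lambda^{-1})$ in $L^2$. Hence $z_\lambda$ differs from the Neumann wave with the same Cauchy data by $O(\lambda^{-1})$ in $H^1\times L^2$. As $\lambda\to\infty$,
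\[
\|z_\lambda(t)\|_X^2\to\int_\Omega\left(|\partial_r\phi|^2+r\right)|a(t,\cdot)|^2\,\d\mu.
\]
Since $|\dot r(0)|\le1/2$, one of the functions $|V_j\phi|$ is bounded below near $\gamma(0)$ by a fixed positive constant. For that $j$,
\[
\partial_tz_\lambda(0)=-V_j\big(z_\lambda(0)/V_j\phi\big)+O_{L^2}(\lambda^{-1}).
\]
Thus $\|\partial_tz_\lambda(0)\|_Y\le C\|z_\lambda(0)\|_X+o(1)$. We apply (i), let $\lambda\to\infty$, and then shrink the support of $a$. This proves \eqref{class}.

(iii) Suppose that $k_0(y_0,\eta_0)\le0$ for some $\eta_0\ne0$. Start $\gamma$ at $(r,y)=(\eps^2,y_0)$, with $\dot r(0)=\eps$ and with $\eta$ a positive multiple of $\eta_0$. The geodesic equation gives
\[
\ddot r=-\tfrac12\partial_r|\eta|_r^2\ge-C(\eps^2+t),\qquad\text{so}\quad r(t)\ge\eps^2+\eps t-C(\eps^2t^2+t^3).
\]
Take $t_0=c_1\eps^{1/2}$, with $c_1>0$ small and fixed. For small $\eps$, the geodesic stays in $\Omega$ up to time $t_0$, and $r(t_0)\ge c_1\eps^{3/2}/2$. The right-hand side of \eqref{class} is $2C\eps^2$, which is a contradiction as $\eps\to0$. Hence $\bo$ is strictly convex.

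Finally, (i) implies \eqref{BLR}. Therefore no ray can avoid $\bar\Gamma$ on $[0,T]$.
\end{proof}

In the presence of a diffractive point, there may be no reachable space independent of $T$ at all.

\begin{proposition}\label{pr_T}
Let a geodesic $\gamma$ be tangent to $\bo$ at $t=0$, at a point of $\Gamma$ and in a direction in which $k_0<0$. Assume that its continuation for $t>0$ meets $\bo$ only transversely, and finitely many times on each bounded interval. Then $\mathcal R_T(\Gamma)\subsetneq\mathcal R_{T+\delta}(\Gamma)$ for all $T>0$ and $\delta>0$.
\end{proposition}

\begin{proof}
The space $\mathcal R_T(\Gamma)$ consists of the states produced at time $T+\delta$ by the controls supported in $t>\delta$. This gives the inclusion, and it shows that we may take $\delta$ small. If the two spaces are equal, then \eqref{transp} and the uniform boundedness principle imply
\begin{equation}\label{stat}
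\|u\|_{L^2((0,T+\delta)\times\Gamma)}\le C\|u\|_{L^2((\delta,T+\delta)\times\Gamma)}
\end{equation}
for the elementary waves, hence for all waves of finite energy.

Consider the broken ray that reflects at $\gamma(0)$ at time $\delta/2$, with the tangential direction of $\gamma$ and at a small angle $\theta$ with the wall. Since $k_0<0$, it has no other contact with $\bo$ for $0\le t\le\delta$. As $\theta\to0$, it converges to $\gamma(t-\delta/2)$ on $[0,T+\delta]$. In particular, the number of its later reflections stays bounded, and their angles stay away from zero.

Take a Gaussian beam along this ray \cite{Ra}, normalized in $L^2(\Omega)$. We construct it to an order high enough that its difference from an exact Neumann wave tends to zero in $H^1$. At a transversal reflection, the Dirichlet trace is twice that of the incident wave, to leading order; see also \cite[Section~6]{SY}. By conservation of the flux, a reflection at an angle $\theta'$ contributes $4/\sin\theta'$ to $\int|u|^2\,\d S\,\d t$ in the high frequency limit. In that limit, the square of the left-hand side of \eqref{stat} is at least $4/\sin\theta$, while the right-hand side is bounded independently of $\theta$. This is a contradiction.
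\end{proof}

For an example with $P=-\Delta$ and $\Gamma=\bo$, start with an ellipse and a billiard trajectory through a focus, not along the major axis. Its chords converge to the major axis. Hence there is a small disk tangent to the first chord and disjoint from all later ones. Removing that disk gives a domain to which Proposition~\ref{pr_T} applies.

We leave open whether a convex domain whose curvature vanishes somewhere has a reachable space independent of $T$ for large $T$. By Theorem~\ref{thm_nec}, that space could not be $X\times Y$.

\end{document}
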